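\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\OO}{\mathcal O}\newcommand{\II}{\mathcal I}\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}\newcommand{\RR}{\mathcal R}\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}\newcommand{\MM}{\mathcal M}\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}\newcommand{\DD}{\mathcal D}\newcommand{\HH}{\mathcal H}
\newcommand{\mc}{\mathcal}\newcommand{\mf}{\mathfrak}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\XX}{\mathbb X}
\newcommand{\naive}{na{\"\i}ve}
\DeclareMathOperator{\HB}{H}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{maintheorem}[equation]{Main Theorem}
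\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{assumptions}[equation]{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\begin{document}
\title{Birationally geometric algebras in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the connected graded noetherian domains $A$, over an algebraically closed field $k$, whose graded quotient ring is $k(X)[t,t^{-1};\sigma]$ for an automorphism $\sigma$ of a projective variety $X$ of any dimension. When $A$ is generated in degree one, it agrees in large degree with the \naive\ blowup algebra of a projective model of $X$ along a subscheme of codimension at least two whose translates satisfy a transversality condition. For arbitrary generators, a Veronese ring of $A$ is the section ring of a finitely generated system of ideal sheaves satisfying the same condition. Conversely, all the rings in these lists are noetherian. This answers two questions of Rogalski and Stafford.
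\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A graded domain that is birational to a commutative variety ought to be describable by commutative geometry. Rogalski and Stafford \cite{RS} gave such a description for birationally geometric surfaces generated in degree one. In \cite[Section~1.5]{RS} they asked for a version in every dimension, and for a version allowing generators of higher degree. We remove both restrictions simultaneously.

\subsection{The results}
The base field $k$ is algebraically closed, of any characteristic and cardinality. A \emph{variety} is an integral separated $k$-scheme of finite type, and points are closed unless they are called generic. A \emph{cg} algebra is an algebra $A=\bigoplus_{n\ge0}A_n\neq k$ with $A_0=k$ and all $A_n$ finite dimensional. The grading of a noetherian cg domain is scaled so that its graded quotient ring is $Q(A)=D[t,t^{-1};\sigma]$ with $\deg t=1$. As in \cite{RS}, $A$ is \emph{birationally geometric} if $D$ is the function field of a projective variety on which $\sigma$ is an automorphism.

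Let $X$ be a scheme of finite type with an automorphism $\sigma$, and write $\FF^\sigma=\sigma^*\FF$. Given a sequence of sheaves $(\FF_n)_{n\geq 0}$, we put
\[
\FF_{a,b}=\FF_{b-a}^{\sigma^a}\qquad\text{for integers } a\le b.
\]
A \emph{system of ideals} $\II_\bullet$ is a sequence of ideal sheaves with $\II_0=\OO_X$ and $\II_{a,b}\II_{b,c}\subseteq\II_{a,c}$ that is finitely generated: for some $r$, one has $\II_n=\sum_{i=1}^r\II_{0,i}\II_{i,n}$ for all $n>r$. We set
\[
Z=\mc V(\II_1)\qquad\text{and}\qquad Z_{a,b}=\bigcup_{a\le j<b}\sigma^{-j}(Z).
\]
If $X$ is a projective variety and $\LL$ is invertible, put $\LL_n=\LL\otimes\LL^\sigma\otimes\dots\otimes\LL^{\sigma^{n-1}}$ and
\[
R(X,\II_\bullet,\LL,\sigma)=\bigoplus_{n\ge0}\HB^0(X,\II_n\LL_n)\,t^n\ \subseteq\ k(X)[t,t^{-1};\sigma].
\]
The basic system is $\II_n=\II\II^\sigma\cdots\II^{\sigma^{n-1}}$, where $\II$ defines a subscheme $Z$. The ring is then the \emph{\naive\ blowup algebra} $R(X,Z,\LL,\sigma)$ of \cite{KRS,RS0}, except that we allow $\dim Z>0$. For $Z=\emptyset$ it is the twisted homogeneous coordinate ring of \cite{AV}.

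\begin{definition}\label{def-sat}
A system $\II_\bullet$ is \emph{saturating} if the following hold.
\begin{enumerate}
\item[(S1)] For each point $x$, one has $\sigma^j(x)\in Z$ for only finitely many $j\in\ZZ$.
\item[(S2)] For each closed subvariety of $X$, with ideal $\JJ$, there is $m$ such that, for all $n\ge0$,
\[
\JJ\cap\II_{0,n}=\JJ\II_{0,n}\ \text{ off } Z_{0,m}\qquad\text{and}\qquad \JJ\cap\II_{-n,0}=\JJ\II_{-n,0}\ \text{ off } Z_{-m,0}.
\]
\end{enumerate}
A subscheme is \emph{saturating} if its basic system is. The data $(X,\II_\bullet,\LL,\sigma)$ are \emph{admissible} if:
\begin{enumerate}
\item[(i)] $X$ is a projective variety, $\LL$ is $\sigma$-ample and each $\II_n\LL_n$ is globally generated;
\item[(ii)] there is an effective Cartier divisor $\Omega$ such that, for all $n\ge1$, $\II_n=\OO_X(-\Omega)\II_n'$ for an ideal $\II'_n$ with $\operatorname{codim}\mc V(\II'_n)\ge2$;
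\item[(iii)] $\II_\bullet$ is saturating.
\end{enumerate}
\end{definition}

Since $(\JJ\cap\II)/\JJ\II=\Tor_1(\OO_X/\JJ,\OO_X/\II)$, condition (S2) asks that every subvariety meet the schemes $\mc V(\II_{0,n})$ and $\mc V(\II_{-n,0})$ transversally, away from finitely many translates of $Z$. For a zero dimensional $Z$ in a projective variety of dimension at least two, saturation is equivalent to critical density of the orbits of its points (compare Proposition~\ref{noeth} with \cite[Proposition~2.12]{RS0}). Our terminology therefore extends that of \cite{RS}.

\begin{maintheorem}\label{main}
Let $A$ be a cg domain.
\begin{enumerate}
\item $A$ is noetherian and birationally geometric if and only if some Veronese ring of $A$ is isomorphic to $R(X,\II_\bullet,\LL,\sigma)$ for admissible data.
\item Suppose that $A$ is generated in degree one. Then $A$ is noetherian and birationally geometric if and only if it is isomorphic to a graded subalgebra of finite codimension in some $R(X,Z,\LL,\sigma)$, where $X$ is a projective variety, $Z$ is a possibly empty saturating subscheme of codimension at least two, $\LL$ is $\sigma$-ample and $\II_Z\LL$ is globally generated.
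\end{enumerate}
\end{maintheorem}

The forward implication of part (2) for $\dim X=2$ is \cite[Theorem~1.1]{RS}. The Veronese ring in part (1) is needed even for commutative algebras. In the following consequence, $\qgr A$ is the category of noetherian graded right modules modulo finite dimensional ones.

\begin{corollary}\label{maincor}
Let $A\subseteq R(X,Z,\LL,\sigma)$ be as in Theorem~\ref{main}(2).
\begin{enumerate}
\item The pair $(X,\sigma)$ and the dimension of $Z$ are determined by $A$.
\item The simple objects of $\qgr A$ correspond bijectively to the points of $X$.
\item $A$ is strongly noetherian if and only if $Z=\emptyset$.
\end{enumerate}
\end{corollary}

Over $\overline{\mathbb F}_p$ every point is periodic, so (S1) forces $Z=\emptyset$. Over that field, every noetherian birationally geometric cg domain therefore has a Veronese ring that is a twisted homogeneous coordinate ring.

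\subsection{An example}
Centres of positive dimension first appear for threefolds. In characteristic zero, let $\sigma=\operatorname{diag}(1,p_1,p_2,p_3)$ act on $\PP^3$, with the $p_i$ multiplicatively independent. Let $Z$ be a line that meets no coordinate line. After $\sigma$ is replaced by a power, $R(\PP^3,Z,\OO(1),\sigma)$ is noetherian. Its high Veronese rings are generated in degree one, and they show that Theorem~\ref{main}(2) would be false if $Z$ were required to be finite. See Example~\ref{curve}.

\subsection{History}
Curves were classified by Artin and Stafford \cite{AS}. In any dimension, Rogalski and Zhang \cite{RZ} showed that a \emph{strongly} noetherian, birationally commutative domain generated in degree one is a twisted homogeneous coordinate ring in large degree. After \cite{RS}, Sierra removed the degree one hypothesis for surfaces: working over an uncountable field, she classified those of Gelfand--Kirillov dimension three in terms of ADC rings and their idealizers \cite{Si1,Si2}. Her work on Gelfand--Kirillov dimension five is reported in \cite{RSi}. Example~\ref{adc} derives her normal form from Theorem~\ref{main}.

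In higher dimensions, noetherian examples came from \naive\ blowups at finite schemes \cite{KRS,RS0} and from geometric idealizers \cite{Si3}. Condition (S2) adapts the \emph{critical transversality} of \cite{Si3} to translates that may meet one another. Nevins and Sierra \cite{NS} recognized \naive\ blowups at finite schemes in any dimension. They assume, among other things, that a projective variety corepresenting tails of point modules is given and that a certain indeterminacy locus is countable.

\subsection{The proofs}
Three ideas drive the argument. First, by the Hilbert basis theorem, the sheaves generated by a noetherian algebra $A$ form a noetherian bimodule algebra on \emph{every} equivariant model. Second, the eventual support of a module that is finitely generated on both sides is recurrent under $\sigma$. Once we have a model on which each orbit meets the base locus finitely often, this forces many error terms to vanish. Such a model is obtained by one equivariant blowup (Section~\ref{sec-tame}) and is then contracted (Section~\ref{sec-construct}). Third, a resolution of $\OO_X$ over the bimodule algebra reduces the ampleness of $\{\II_n\LL_n\}$ to Fujita's vanishing theorem (Section~\ref{sec-ample}).

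We owe several further ideas to earlier work. The use of polynomial growth of intersection numbers is Keeler's \cite{Ke}. The stabilization arguments in Proposition~\ref{tame-model} and Theorem~\ref{contract} are inspired by \cite[Sections~2 and~4]{RS}. The induction in Section~\ref{sec-surj} follows the plan of \cite[Theorem~4.1]{AS} and \cite[Section~9]{RS}.

\subsection{Questions}
The geometric hypothesis cannot be weakened to commutativity of $Q(A)_0$, because Rogalski and Sierra \cite{RSi} found noetherian birationally commutative surfaces that are not birationally geometric. We do not classify such algebras. We also leave open whether the rings of Theorem~\ref{main} remain noetherian when global generation of $\II_n\LL_n$ is dropped.

\section{Bimodule algebras}\label{sec-bimod}
In this section $X$ is any scheme of finite type with an automorphism $\sigma$. We describe the bimodule algebras of \cite{AV,VdB} in a form in which all maps are $\OO_X$-linear.

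A \emph{bimodule algebra} $\RR$ is a sequence of coherent sheaves $\RR_n$, with $\RR_0=\OO_X$, and unital associative products $\RR_{a,b}\otimes\RR_{b,c}\to\RR_{a,c}$ compatible with $\sigma^*$. A \emph{right module} is a sequence $(\MM_n)_{n\in\ZZ}$ of quasi-coherent sheaves with an action $\MM_a\otimes\RR_{a,b}\to\MM_b$. It is \emph{coherent} if it is a quotient of a finite sum of modules $\FF\otimes\RR_{a,\bullet}$ with $\FF$ coherent. Left modules have maps $\RR_{a,b}\otimes\MM_b\to\MM_a$ and are treated in the same way. Reflecting the index set exchanges left with right and $\sigma$ with $\sigma^{-1}$; this is what ``by symmetry'' will mean.

We call $\RR$ \emph{noetherian} if coherent modules on either side satisfy the ascending chain condition (ACC). In that case $\RR$ is generated in finitely many degrees. Modules can be restricted to arbitrary open sets, and ACC is a local property. Replacing $\RR_n$ by $\RR_n\otimes\LL_n$, for $\LL$ invertible, does not change the module categories.

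\begin{lemma}\label{hilbert}
\begin{enumerate}
\item Factors and Veronese subalgebras $\RR^{(e)}$ of a noetherian bimodule algebra $\RR$ are noetherian. If $\MM$ is a coherent $\RR$-module, then $(\MM_{en})_n$ is a coherent $\RR^{(e)}$-module.
\item If $A$ is a noetherian cg algebra, then the bimodule algebra $\OO_X\otimes_kA$ is noetherian.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The claim for factors is clear. A submodule of $(\MM_{en})$ is recovered from the $\RR$-submodule of $\MM$ that it generates, so $(\MM_{en})$ has ACC.

(2) Over an affine open set $\Spec C$, a coherent module is a finitely generated graded module over $C\otimes_kA$. This ring is noetherian by the Hilbert basis theorem, since $C$ is finitely generated.
\end{proof}

\begin{definition}
Let $\RR$ be generated in degrees $\le r$. Let $U_{a,b}$ be the open set on which, for all $a\le i\le j\le l\le b$, the sheaf $\RR_{i,j}$ is invertible and $\RR_{i,j}\otimes\RR_{j,l}\to\RR_{i,l}$ is an isomorphism. We call $\RR$ \emph{tame} if each point $x$ lies in $U_{a,b}$ whenever $[a,b]$ avoids some bounded interval depending on $x$. An integer $p$ is a \emph{cut} for $x$ if $x\in U_{p-r,p+r}$.
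\end{definition}

\begin{lemma}\label{cuts}
If $p$ is a cut for $x$, then $\RR_{a,p}\otimes\RR_{p,b}\to\RR_{a,b}$ is surjective at $x$ for all $a\le p\le b$. If $\RR$ is tame, there is $\ell$ such that, for every $x$, any $\ell$ consecutive integers include a cut for $x$.
\end{lemma}
\begin{proof}
The sheaf $\RR_{a,b}$ is spanned by products of sheaves $\RR_{i,j}$ with $j-i\le r$, and a factor with $i<p<j$ splits at $x$. If $\RR$ is tame, finitely many of the sets $U_{p-r,p+r}=\sigma^{-p}U_{-r,r}$ cover $X$. Translate this cover by powers of $\sigma$.
\end{proof}

A sequence $(\EE_n)_{n\ge0}$ of coherent sheaves is \emph{two-sided} if $\EE_{0,\bullet}$ carries the structure of a coherent right module and $\EE_{\bullet,0}$ that of a coherent left module. For example, the quotient of two nested ideals of a noetherian $\RR$ is two-sided.

\begin{lemma}\label{support}
Let $\RR$ be noetherian and $\EE$ two-sided. The sets $S_m=\bigcup_{n\ge m}\Supp\EE_n$ equal a fixed closed set $S$ for $m\gg0$, and each $x\in S$ has $\sigma^a(x)\in S$ for infinitely many $a>0$.

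In particular, $\EE_n=0$ for $n\gg0$ provided that, for each $x$ and each $a\gg0$, the stalk $(\EE_{a,b})_x$ vanishes for $b\gg a$.
\end{lemma}
\begin{proof}
The right module $\EE_{\ge m}$ is generated in finitely many degrees, so $S_m$ is closed. The $S_m$ decrease and hence stabilize. Coherence on the left gives $\Supp\EE_n\subseteq\bigcup_{i=1}^r\sigma^{-i}\Supp\EE_{n-i}$ for $n\gg0$. Thus $S\subseteq\bigcup_{i=1}^r\sigma^{-i}S$, which proves the recurrence. Finally, $\sigma^a(x)\in S$ means that $(\EE_{a,b})_x\ne0$ for arbitrarily large $b$.
\end{proof}

\begin{lemma}\label{perfect}
Let $\RR$ be noetherian and tame, and let $d=\dim X$.
\begin{enumerate}
\item If $Y$ is a $\sigma$-invariant closed subscheme and $i\ge1$, then $\Tor_i(\OO_Y,\RR_n)=0$ for $n\gg0$.
\item For $n\gg0$, every stalk of $\RR_n$ has projective dimension at most $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\EE_n=\Tor_i(\OO_Y,\RR_n)$. Invariance of $Y$ gives $\EE_{a,b}=\Tor_i(\OO_Y,\RR_{a,b})$. A local free resolution of $\OO_Y$ exhibits $\EE_{0,\bullet}$ and $\EE_{\bullet,0}$ as subquotients of coherent modules, so $\EE$ is two-sided. As $\EE_{a,b}$ vanishes on $U_{a,b}$, Lemma~\ref{support} applies.

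(2) Let $Y_0=X_{\rm red}$ and let $Y_{j+1}$ be the reduced singular locus of $Y_j$. These finitely many subschemes are invariant, and each point $x$ is a regular point of some $Y_j$. For $n\gg0$, part (1) gives $\Tor_i(\OO_{Y_j},\RR_n)=0$ for all $j$ and $1\le i\le d+1$. The change of rings spectral sequence for $\OO_X\to\OO_{Y_j}\to k(x)$ then gives $\Tor_{d+1}(k(x),\RR_n)=0$.
\end{proof}

\section{Saturating systems}
Let $\II_\bullet$ be a system of ideals satisfying (S1) on a scheme $X$ of finite type. It is a tame bimodule algebra, since off $Z_{a,b}$ one has $\II_{i,j}=\OO_X$ for $a\le i\le j\le b$. We determine when it is noetherian, and then describe its ideals and modules.

\begin{proposition}\label{noeth}
The bimodule algebra $\II_\bullet$ is noetherian if and only if it satisfies {\rm(S2)}.
\end{proposition}
\begin{proof}
By symmetry we consider right modules only. If $\II_\bullet$ is noetherian, the right ideal $(\JJ\cap\II_{0,n})_n$ is generated in degrees $\le m$ for some $m$. Off $Z_{0,m}$, its term of degree $n\ge m$ is $\sum_{i\le m}\JJ\II_{i,n}=\JJ\II_{0,n}$. For $n<m$ there is nothing to check.

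Conversely, assume (S2). We prove by noetherian induction on a closed set $W$ that every coherent module $\MM$, defined on an open set and supported in $W$, has ACC. It suffices to work near a point $x\in W$. Choose $a$ such that $\MM$ is generated in degrees $\le a$ and $\sigma^j(x)\notin Z$ for $j\ge a-r$. By Lemma~\ref{cuts}, $\MM_{\ge a}$ is a quotient of $\MM_a\otimes\II_{a,\bullet}$ on an affine neighbourhood of $x$. A prime filtration of $\MM_a$ and the induction hypothesis reduce us to the case where $W$ is a subvariety and $\MM=\OO_W\otimes\II_{a,\bullet}$.

Apply (S2) to $\sigma^a(W)$. After removing a set $Z_{a,m}$, which does not contain $x$, we have $\MM_n\subseteq\OO_W$ for all $n$. Let $\MM'$ be a submodule with $\MM'_n\ne0$. At the generic point of $W$, both $\MM'_n$ and all the $\II_{i,j}$ with $a\le i\le j$ are unit ideals. So the coherent module $\MM_{\ge n}/\MM'_n\II_{n,\bullet}$ is supported on a proper closed subset of $W$, and it has ACC by induction. Hence $\MM/\MM'$ has ACC for every $\MM'\ne0$, as required.
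\end{proof}

\begin{lemma}\label{ideals}
Assume that $\II_\bullet$ is saturating. Let $\GG$ be a two-sided ideal of $\II_\bullet$, and let $\JJ=\sum_{a\le b}\GG_{a,b}$, an invariant ideal sheaf. Then $\GG_n=\JJ\cap\II_n=\JJ\II_n$ for $n\gg0$. The second equality holds for every invariant ideal sheaf $\JJ$.
\end{lemma}
\begin{proof}
Being coherent and invariant, $\JJ$ is the sum of the $\GG_{a,b}$ with $[a,b]\subseteq[0,m]$, for some $m$. For $n\ge m$ we have $\GG_n\supseteq\II_{0,a}\GG_{a,b}\II_{b,n}$ for these intervals, and so $\GG_n=\JJ$ off $Z_{0,n}$. Apply Lemma~\ref{support} to $(\JJ\cap\II_n)/\GG_n$. The remaining assertions are the case $\GG_n=\JJ\II_n$.
\end{proof}

\begin{lemma}\label{bound}
Assume that $X$ is projective and $\II_\bullet$ is saturating. Let $\MM$ be a coherent right module and put $T=\bigcup_n\Supp\MM_n$. There is a coherent sheaf $\FF$, supported in $T$, such that $h^0(\MM_n\otimes\NN)\le h^0(\FF\otimes\NN)$ for all $n$ and all invertible sheaves $\NN$.
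\end{lemma}
\begin{proof}
We use noetherian induction on the closed set $T$. Finitely many $\MM_n$ may be discarded, by adding them to $\FF$. Let $\eta$ be a generic point of $T$. For $j\ge i\gg0$ the ideal $\II_{i,j}$ is the unit ideal at $\eta$, and the action of $1$ gives maps $\MM_{i,\eta}\to\MM_{j,\eta}$. They are eventually surjective by Lemma~\ref{cuts}. As these modules have finite length, the maps are bijective for $j\ge i\ge a$, say.

Let $\widetilde\FF$ be the pushforward of $\MM_{a,\eta}$ from $\Spec\OO_{X,\eta}$ to $X$. We obtain maps $\MM_n\to\widetilde\FF$ for $n\ge a$, under which the action of $\II_\bullet$ becomes multiplication by functions. Since $\MM_{\ge a}$ is coherent, their images lie in a single coherent subsheaf $\FF'$. Their kernels form a coherent module $\MM'$ vanishing at $\eta$. Take the direct sum of $\FF'$ with the sheaf supplied by induction for $\MM'$.
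\end{proof}

\section{Ampleness}\label{sec-ample}
In this section we prove that admissible data give noetherian rings. An automorphism of a projective scheme $X$ is \emph{quasi-unipotent} if its eigenvalues on Cartier divisors modulo numerical equivalence are roots of unity. We use two known results.
\begin{itemize}
\item (Keeler \cite[Theorem~1.3]{Ke}.) $\LL$ is $\sigma$-ample if and only if $\sigma$ is quasi-unipotent and some $\LL_m$ is ample.
\item (Fujita \cite{Fj}.) For $\HH$ ample and $\FF$ coherent, there is $m$ such that $\HB^i(\FF\otimes\HH^{m}\otimes\NN)=0$ for all $i>0$ and all nef invertible sheaves $\NN$.
\end{itemize}
Fix a very ample sheaf $\HH$. In numerical statements we write invertible sheaves additively, and $\NN\ge\NN'$ means that $\NN-\NN'$ is nef.

\begin{lemma}\label{numerical}
Let $\sigma$ be a quasi-unipotent automorphism of a projective variety $X$.
\begin{enumerate}
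\item Let $\Pi$ be the real span of the constants and the sequences $j\mapsto(\NN^{\sigma^j}\cdot C)$, for invertible sheaves $\NN$ and curves $C$. There is $c>0$ such that, for $n\gg0$ and all $p\in\Pi$,
\[
\max_{0\le j\le n}|p(j)|\le\frac cn\sum_{0\le j<n}|p(j)|.
\]
\item Fix integers $r,s$ and a finite set $\Sigma$ of invertible sheaves. There is $\delta>0$ with the following property for $n\gg0$. If $0=a_0<\dots<a_q=n$ has gaps at most $r$, and all but at most $s$ of $\NN^{(0)},\dots,\NN^{(q-1)}\in\Sigma$ are ample, then
\[
\sum_{i<q}(\NN^{(i)})^{\sigma^{a_i}}\ge\delta n\,\HH^{\sigma^j}\qquad\text{for all } 0\le j\le n.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) There is $e$ such that, on each residue class modulo $e$, every $p\in\Pi$ agrees with a polynomial $g$ of bounded degree. Put $f(u)=g(nu)$. On $[0,1]$ one has $\sup|f'|\le c'\sup|f|$, where $c'$ depends only on the degree. So $|f|\ge\frac12\sup|f|$ on a subinterval of fixed length. For $n\gg0$, that subinterval contains a fixed positive proportion of the points $j/n$ with $j$ in the given class.

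(2) Choose $\epsilon,c_1>0$ such that $\NN\ge\epsilon\HH_r$ for the ample $\NN\in\Sigma$, and $\NN\ge\epsilon\HH_r-c_1\HH$ for all $\NN\in\Sigma$. By (1), $\HH^{\sigma^j}\le(c/n)\HH_n$ for $0\le j\le n$. The sum is therefore at least $(\epsilon-sc_1c/n)\HH_n$. For $n\gg0$ this is at least $(\epsilon n/2c)\HH^{\sigma^j}$.
\end{proof}

\begin{assumptions}\label{ass-ample}
For the rest of the section $(X,\II_\bullet,\LL,\sigma)$ is admissible, $d=\dim X$ and $\RR_n=\II_n\LL_n$. For a closed subscheme $Y$, put $\RR^Y_n=\II_n\OO_Y\otimes\LL_n$.
\end{assumptions}

By Proposition~\ref{noeth} and Lemma~\ref{hilbert}, $\RR^Y$ is a noetherian bimodule algebra when $Y$ is invariant, and admissibility passes to Veronese subalgebras. Call a coherent sheaf \emph{positive} if it is a quotient of a finite direct sum of ample invertible sheaves on $X$. Sums, quotients and tensor products of positive sheaves are positive.

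\begin{lemma}\label{vanishing}
Let $\mc S$ be a right noetherian bimodule algebra on an invariant closed subscheme $Y\subseteq X$, with $\mc S_n$ positive for all $n\ge1$. Then every coherent right $\mc S$-module $\MM$ has $\HB^i(\MM_n)=0$ for $i>0$ and $n\gg0$.
\end{lemma}
\begin{proof}
If $\cdots\to\FF_1\to\FF_0\to\FF\to0$ is exact and $\HB^i(\FF)\ne0$, then $\HB^{i+p}(\FF_p)\neq0$ for some $p$, and necessarily $i+p\le d$. Every coherent module has a resolution by finite sums of modules $\NN\otimes\mc S_{e,\bullet}$, with $\NN$ invertible on $X$. After shifting, we may thus assume that $\MM=\NN'\otimes\mc S_{0,\bullet}$ with $\NN'$ invertible.

Choose such a resolution $\mc P_\bullet$ of the right ideal $\mc S_{\ge1}$, in which every $e\ge1$. By positivity we may take all the sheaves $\NN$ in $\mc P_0$ to be ample. Only finitely many pairs $(\NN,e)$ occur in $\mc P_0,\dots,\mc P_d$. Suppose that $\HB^i(\NN''\otimes\mc S_{a,n})\ne0$, where $\NN''$ is invertible and $a<n$. Pulling the resolution back by $\sigma^a$, we find a pair $(\NN,e)$ in some $\mc P_p$ with $a+e\le n$ and
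\[
\HB^{i+p}(\NN''\otimes\NN^{\sigma^a}\otimes\mc S_{a+e,n})\ne0.
\]

Start from a nonzero group $\HB^i(\MM_n)$ with $i>0$, and repeat this step until $a=n$. At most $d$ of the steps have $p>0$. We reach a sheaf $\OO_Y\otimes\NN'\otimes\bigotimes_l(\NN^{(l)})^{\sigma^{a_l}}$ with nonzero higher cohomology, in which all but at most $d$ of the $\NN^{(l)}$ are ample. For $n\gg0$ this contradicts Lemma~\ref{numerical}(2) and Fujita's theorem.
\end{proof}

The next lemma is where the codimension condition is used.

\begin{lemma}\label{section}
Let $W$ be a $\sigma$-periodic subvariety and $\NN$ an invertible sheaf on $X$. Then $\HB^0(\RR^W_n\otimes\NN^{-1})\ne0$ for some $n\ge1$.
\end{lemma}
\begin{proof}
Passing to a Veronese subalgebra, we may assume that $W$ is invariant. By Lemmas~\ref{perfect} and~\ref{ideals} we may also assume, for all $n\ge1$, that $\II_n$ has finite projective dimension, that $\Tor_i(\OO_W,\II_n)=0$ for $i>0$, and that $\OO_W\otimes\II_n$ is torsion-free on $W$. The same holds for $\II_n'$, which is locally isomorphic to $\II_n$. By (S1), $\II'_n$ is the unit ideal at the generic point of $W$. Hence $\Tor_i(\OO_W,\OO_X/\II'_n)=0$ for $i>0$.

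Let $z$ be a generic point of $W\cap\mc V(\II'_n)$. Auslander's depth formula for Tor-independent modules \cite[Theorem~1.2]{Au} gives $\operatorname{depth}\OO_{W,z}\ge\operatorname{pd}(\OO_X/\II'_n)_z$. The right side is at least $2$, since $\II'_n$ is not principal at $z$. So the ideals $\mc K_n=\II'_n\OO_W$ cut out subschemes of codimension at least two in $W$.

The sheaves $\MM_n=\mc K_{1,n}/(\mc K_{1,n}\cap\mc K_{0,n})$, for $n\ge2$, form a coherent right $\II_\bullet$-module supported in codimension two in $W$. Let $\FF$ be given by Lemma~\ref{bound}, applied on $W$. Put $\DD=\LL_n(-\Omega)\otimes\NN^{-1}$, so that $\mc K_{0,n}\otimes\DD=\RR_n^W\otimes\NN^{-1}$. Comparing $\mc K_{j,n}$ with $\mc K_{j+1,n}$ for each $j$ gives
\begin{equation}\label{count}
h^0(\mc K_{0,n}\otimes\DD)\ \ge\ h^0(\mc K_1\otimes\DD^{\sigma^{1-n}})-\sum_{j=0}^{n-2}h^0(\FF\otimes\DD^{\sigma^{-j}}).
\end{equation}
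Since some $\LL_m$ is ample, Lemma~\ref{numerical}(2) shows that each $\DD'=\DD^{\sigma^{-j}}$ with $0\le j\le n$ satisfies $\DD'\ge\delta n\HH$ when $n\gg0$. By Fujita's theorem, the terms on the right of \eqref{count} are then Euler characteristics. Let $w=\dim W$. The number $v=(\DD'^{\,w}\cdot W)$ is positive and independent of $j$.

By Riemann--Roch \cite[Theorem~18.3]{Fu}, a coherent sheaf $\GG$ on $W$ has rational cycle classes $\tau_i(\GG)$, of dimension $i\le\dim\Supp\GG$, with $\chi(\GG\otimes\DD')=\sum_i(\DD'^{\,i}\cdot\tau_i(\GG))/i!$ and $\tau_w(\GG)=(\operatorname{rk}\GG)[W]$. Let $T\subseteq W$ be a fixed subvariety of dimension $i$. Cutting by hypersurfaces containing $T$ shows that $c_T\HH^{w-i}\cdot[W]-[T]$ is rationally equivalent to an effective cycle for some $c_T$. Therefore
\[
0\le(\DD'^{\,i}\cdot T)\le c_T(\DD'^{\,i}\cdot\HH^{w-i}\cdot W)\le c_T(\delta n)^{i-w}v.
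\]
The right side of \eqref{count} is consequently at least $v\,\bigl(1/w!-O(n^{-1})-n\,O(n^{-2})\bigr)$, which is positive for $n\gg0$.
\end{proof}

\begin{theorem}\label{ample}
Let $\MM$ be a coherent right $\RR$-module. For $n\gg0$, the sheaf $\MM_n$ is globally generated and has no higher cohomology. The symmetric statement holds for left modules.
\end{theorem}
\begin{proof}
We first show, by noetherian induction on invariant closed subschemes $Y\ne\emptyset$, that $\RR^Y_n$ is positive for $n\gg0$.

\textbf{Step 1.} For $n\ge1$, let $\GG_n$ be the largest positive subsheaf of $\RR^Y_n$. Since each $\RR_m$ is globally generated, $\GG$ is a two-sided ideal. Let $W$ be an associated subvariety of $Y$; it is periodic. There is an injection $\NN^{-1}\otimes\OO_W\to\OO_Y$ for some invertible sheaf $\NN$ on $X$, and hence an injection $\NN^{-1}\otimes\RR^W_n\to\RR_n^Y$. Lemma~\ref{section}, applied to $\NN\otimes\HH$, now shows that $\GG\ne0$.

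By Lemma~\ref{ideals}, there are an invariant ideal $0\ne\JJ\subseteq\OO_Y$ and an integer $n_0$ such that $\GG_n=\JJ\RR^Y_n$ and $\RR^Y_n/\JJ\RR^Y_n=\RR_n^{\mc V(\JJ)}$ for $n\ge n_0$. By induction we may assume that both sheaves are positive for $n\ge n_0$.

\textbf{Step 2.} Let $N=n_0+\ell$, with $\ell$ as in Lemma~\ref{cuts}. Define bimodule algebras by
\[
\mc T_q=\bigoplus_{a=0}^q\JJ^a\RR^Y_{qN},\qquad \mc S'_q=\JJ^q\RR^Y_{qN},\qquad \mc S''_q=\bigoplus_{a=0}^q\JJ^a\RR^Y_{qN}/\JJ^{a+1}\RR^Y_{qN}.
\]
On an affine open set where $\JJ$ has $s$ generators, $\mc T_{0,\bullet}$ is a quotient of $\bigl(\RR_{0,qN}\otimes k[z_0,\dots,z_s]_q\bigr)_q$. The latter has ACC, by the Hilbert basis theorem for the module $\RR^{(N)}_{0,\bullet}[z_0,\dots,z_s]$ and the argument of Lemma~\ref{hilbert}(1). So $\mc T$ and its factors $\mc S'$ and $\mc S''$ are right noetherian.

At any point we can choose cuts $p_i\in[iN,iN+\ell)$ for $0<i<q$. Hence $\RR^Y_{qN}$ is the sum of the products $\RR^Y_{p_0,p_1}\cdots\RR^Y_{p_{q-1},p_q}$ over all sequences $0=p_0<\dots<p_q=qN$ with gaps at least $n_0$. Distribute $a$ copies of $\JJ$ among $a$ distinct factors. Step~1 then shows that $\mc S'_q$ and $\mc S''_q$ are positive for $q\ge1$.

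\textbf{Step 3.} The sheaf $\RR^Y_{qN}$ has a filtration whose factors are $\mc S'_q$ and summands of $\mc S''_q$. Lemma~\ref{vanishing} therefore gives $\HB^i(\RR^Y_{qN}\otimes\HH^{-1-i})=0$ for $i>0$ and $q\gg0$. By Castelnuovo--Mumford regularity, $\RR^Y_{qN}\otimes\HH^{-1}$ is globally generated. Thus $\RR^Y_{qN}=\GG_{qN}=\JJ\RR^Y_{qN}$. The invariant set $\mc V(\JJ)$ then lies in $Z_{0,qN}$, so it is empty by (S1). Hence $\RR^Y_n=\GG_n$ for $n\ge n_0$, which completes the induction.

Taking $Y=X$, we find that some Veronese subalgebra of $\RR$ is positive in all positive degrees. Apply Lemma~\ref{vanishing} to each residue class of degrees of $\MM$, using Lemma~\ref{hilbert}(1). This gives the vanishing. Applying it to the modules $\HH^{-i}\otimes\MM$ gives global generation, by regularity. The sheaves $\RR_{-n,0}$ are also positive for $n\gg0$, so this paragraph applies equally to left modules.
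\end{proof}

For an invariant closed subscheme $Y$, put $R(Y)=k\oplus\bigoplus_{n\ge1}\HB^0(\RR^Y_n)t^n$.

\begin{corollary}\label{ring-ideals}
\begin{enumerate}
\item A graded right or left ideal of $R(Y)$ agrees in large degree with the global sections of the one-sided ideal of $\RR^Y$ that it generates. The ring $R(Y)$ is noetherian.
\item A nonzero graded ideal of $R(Y)$ agrees in large degree with the kernel of $R(Y)\to R(Y')$, for some invariant closed subscheme $Y'\subsetneq Y$.
\item If $B\subseteq R(Y)$ is a graded subalgebra and $B_n$ generates $\RR^Y_n$ for all $n$, then $R(Y)$ is a finitely generated $B$-module on both sides.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The right ideal $\GG$ of $\RR^Y$ generated by a graded right ideal $\mf a$ is generated by finitely many $g_i\in\mf a$, of degrees $e_i$. The kernel of $\bigoplus\RR^Y_{e_i,\bullet}\to\GG$ is coherent, so its $\HB^1$ vanishes in large degree. Thus $\mf a_n\subseteq\HB^0(\GG_n)t^n=\sum g_iR(Y)_{n-e_i}\subseteq\mf a_n$ for $n\gg0$. In particular $\mf a$ is finitely generated. Left ideals are symmetric.

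(2) Combine (1) with Lemma~\ref{ideals}.

(3) By (1), $B_{\ge1}R(Y)$ and $R(Y)B_{\ge1}$ have finite codimension in $R(Y)$. Apply the graded Nakayama lemma.
\end{proof}

\section{A tame model}\label{sec-tame}
We now start from an abstract algebra and look for its geometry.

\begin{assumptions}\label{ass-A}
$A=\bigoplus\overline A_nt^n$ is a noetherian, birationally geometric cg domain with $A_1\ne0$ and $Q(A)=K[t,t^{-1};\sigma]$. We put $V_{a,b}=\overline A_{b-a}^{\,\sigma^a}\subseteq K$.
\end{assumptions}

We identify $V_{a,b}$ with $A_{b-a}$, so that multiplication in $A$ becomes the product $V_{a,b}V_{b,c}\subseteq V_{a,c}$ in $K$. A \emph{model} is a proper variety $X$ with function field $K$ on which $\sigma$ is an automorphism. On any model, the sheaves $\RR_{a,b}=V_{a,b}\OO_X$ form a noetherian bimodule algebra, by Lemma~\ref{hilbert}. The assumptions pass to Veronese rings \cite[Proposition~5.10]{AZ}.

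Let $r$ bound the degrees of the generators and relations of $A$. A graded module is \emph{presented in degrees $\le m$} if its minimal generators and relations have degree at most $m$. It is \emph{thin} if each graded piece has dimension at most one.

\begin{lemma}\label{thin}
\begin{enumerate}
\item If $M$ is a finitely generated graded right $A$-module, then $M_{\ge a}$ is presented in degrees $\le a+r$ for $a\gg0$.
\item There is $N\ge1$ such that, whenever $P=P_{\ge0}$ is thin, presented in degrees $\le r$ and has $P_N\ne0$, then $P_{jN}\ne0$ for all $j\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $i=0,1$, the space $\Tor^A_i(M,k)$ is finite dimensional, and $\Tor^A_{i+1}(M/M_{\ge a},k)$ lies in degrees less than $a+r$. Use the long exact sequence.

(2) Let $F=\bigoplus_{i=0}^rA[-i]$ and $F'=F_{\le r}\otimes_kA$. Every thin module $P=P_{\geq 0}$ presented in degrees $\le r$ is the cokernel of a graded map $F'\to F$. These maps form an affine space $\Spec C$. The universal cokernel $\mc P$ is a noetherian $C\otimes A$-module. If $\mf p$ is maximal among annihilators in $C$ of nonzero elements of such a module, the submodule killed by $\mf p$ is torsion-free over $C/\mf p$. Noetherian induction therefore shows that $\mc P$ has finitely many associated primes over $C$.

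It follows that only finitely many sets $\Supp\mc P_n$ occur, and hence only finitely many sets $s(P)=\{n:P_n\ne0\}$. By (1), the sets $(s(P)-a)\cap\mathbb N$ belong to this finite collection for $a\gg0$. So each $s(P)$ is eventually periodic. Take $N$ to be a large common multiple of the periods.
\end{proof}

By a \emph{valuation} we mean a valuation $\nu$ of $K/k$ with residue field $k$. Every point of a model is the centre of one. Put $w(a,b)=\min\nu(V_{a,b})$. The spaces
\[
M^a_n=V_{a,n}\OO_\nu/V_{a,n}\mf m_\nu\qquad(n\ge a)
\]
are one dimensional and form a cyclic right $A$-module $M^a$.

\begin{lemma}\label{additive}
After $A$ is replaced by a Veronese ring, every valuation satisfies $w(a,b)+w(b,c)=w(a,c)$ whenever $[a,c]$ avoids a bounded interval depending on $\nu$. No replacement is needed if $A$ is generated in degree one.
\end{lemma}
\begin{proof}
The last assertion is clear. Take $N$ from Lemma~\ref{thin}, fix $\nu$ and let $M=M^0$. For $a\gg0$, Lemma~\ref{thin}(2) applies to $(M_{\ge a}/M_aA)[a]$. Thus $M_aA_N=0$ implies that $M_aA_{jN}=0$ for all $j\ge1$. If this happened for infinitely many $a\in N\ZZ$, those $M_a$ would generate a submodule that is not finitely generated. So $M_aA_N=M_{a+N}$ for all large $a\in N\ZZ$. This gives $w(0,a)+w(a,b)=w(0,b)$ for all large $a\le b$ in $N\ZZ$, and additivity follows far to the right. Argue symmetrically on the left and take a common multiple of the two integers $N$.
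\end{proof}

\begin{proposition}\label{tame-model}
If $A$ satisfies the conclusion of Lemma~\ref{additive}, then $\RR$ is tame on some projective model.
\end{proposition}
\begin{proof}
Choose $r$ as above for the present algebra $A$. On any projective model $X_0$, write $\prod_{0\le i<j\le r}\RR_{i,j}=\mf a\NN$, with $\NN$ invertible and $\mf a$ an ideal sheaf. Let $X$ be the blowup of the invariant ideal $\JJ=\sum_{j\in\ZZ}\mf a^{\sigma^j}$. Then $X$ is a projective model, and $\mf a\OO_X=\mf b\cdot\JJ\OO_X$ for an ideal $\mf b$ with $\sum_j\mf b^{\sigma^j}=\OO_X$. A finite subsum already equals $\OO_X$, and so does each of its translates. A product of fractional ideals is invertible only if each factor is. Hence, for each $x\in X$, there are arbitrarily large $a$ such that
\begin{equation}\label{window}
\RR_{i,j}\text{ is invertible at $x$ for all } a\le i\le j\le a+r.
\end{equation}

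Let $\nu$ be centred at $x$, with $w$ additive on $[a_0,\infty)$. Then $M^a\cong M^{a_0}_{\ge a}$ for $a\ge a_0$. By Lemma~\ref{thin}(1), we can choose $a\ge a_0$ satisfying \eqref{window} such that $M^a$ is presented in degrees $\le a+r$. The natural surjection of cyclic modules $\RR_{a,\bullet}\otimes k(x)\to M^a$ is bijective in degrees $\le a+r$, by \eqref{window}. All the defining relations of $M^a$ therefore hold in the source, so the map is bijective. Thus $\RR_{a,j}$ is invertible at $x$ for every $j\ge a$.

For $a\le i\le j$, the fractional ideals $\RR_{a,i}\RR_{i,j}\subseteq\RR_{a,j}$ have the same value under $\nu$. The larger one is principal at $x$, so they are equal at $x$. It follows that $x\in U_{a,b}$ for all $b\ge a$. Intervals far to the left are handled by symmetry.
\end{proof}

\section{Constructing the variety}\label{sec-construct}
Keep Assumptions~\ref{ass-A}, and let $X$ be a projective model on which $\RR$ is tame. Tameness passes to Veronese subalgebras. We now identify those points of $X$ that $A$ cannot distinguish.

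Let $V_{a,b}(x)$ be the kernel of $V_{a,b}\to\RR_{a,b}\otimes k(x)$, and write $x\sim x'$ if $V_{a,b}(x)=V_{a,b}(x')$ for all $b\ge a\gg0$. This is a $\sigma$-invariant equivalence relation.

\begin{lemma}\label{dichotomy}
There is $n_0$ such that, for $b-a\ge n_0$, one has $V_{a,b}(x)=V_{a,b}(x')$ if $x\sim x'$, and $V_{a,b}(x)+V_{a,b}(x')=V_{a,b}$ otherwise.
\end{lemma}
\begin{proof}
By invariance it suffices to treat intervals $[0,n]$. Let $\sigma$ act diagonally on $X\times X$, and let $\mc Q$ be the largest common factor of the two factors $p_1^*\RR$ and $p_2^*\RR$ of $\OO_{X\times X}\otimes A$. The fibre of $\mc Q_{a,b}$ at $z=(x,x')$ is $V_{a,b}/(V_{a,b}(x)+V_{a,b}(x'))$. Let $S$ be the eventual support of $\mc Q$, as in Lemma~\ref{support}.

If $z\in S$, there are arbitrarily large $a$ such that this fibre is nonzero for arbitrarily large $b$. For large $a$ we have $x,x'\in U_{a,b}$, so the two subspaces are hyperplanes and must coincide. On $U_{a,b}$, the subspace $V_{a,b}(x)$ determines
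\[
V_{i,j}(x)=\{v\in V_{i,j}:V_{a,i}\,v\,V_{j,b}\subseteq V_{a,b}(x)\}\qquad\text{for } [i,j]\subseteq[a,b].
\]
Hence $x\sim x'$. Conversely, if $x\sim x'$, then some $\sigma^a(z)$ lies in $E=\bigcap_{j\ge0}\sigma^{-j}S$. This closed set satisfies $\sigma E\subseteq E$, so $\sigma E=E$ and $z\in E\subseteq S$. Thus $S=E$ is the graph of $\sim$, which proves the second assertion.

Give $E$ its reduced structure, and let $\EE$ be the kernel of $p_1^*\RR|_E\to\mc Q|_E$. It is two-sided by Lemma~\ref{hilbert}. Let $U=U_{a-r,b+r}$ and $z\in E\cap(U\times U)$. Then $\mc Q_{a,b'}$ is nonzero at $z$ for some $b'\ge b$. Since $b$ is a cut, $\mc Q_{a,b}$ is also nonzero at $z$. On the reduced scheme $E\cap(U\times U)$, the sheaf $\mc Q_{a,b}$ is therefore a quotient of the invertible sheaf $p_1^*\RR_{a,b}$ with full support. So $\EE_{a,b}$ vanishes there. By Lemma~\ref{support}, $\EE_n=0$ for $n\gg0$. The same holds for $p_2$, and the first assertion follows.
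\end{proof}

Enlarge $n_0$ so that the ratios of elements of $V_{0,n}$ generate $K$ for $n\ge n_0$. If $A$ is not generated in degree one, replace it by $A^{(n_0)}$, so that $n_0=1$. In either case, \emph{$U_{a,b}$ is a union of equivalence classes when $b-a\ge n_0$}. Indeed, $x\in U_{a,b}$ means that each $V_{i,j}(x)$ is a hyperplane and that $V_{i,j}V_{j,l}\not\subseteq V_{i,l}(x)$, for $a\le i\le j\le l\le b$. For $A$ generated in degree one, it simply means that $V_{a,b}(x)$ is a hyperplane.

\begin{theorem}\label{contract}
There are a model $\XX$, an equivariant birational morphism $\pi:X\to\XX$ and an integer $n_1$ such that $\RR$ is tame on $\XX$ and, for $b-a\ge n_1$, the space $V_{a,b}$ immerses the open set $U_{a,b}$ of $\XX$ in $\PP(V_{a,b}^*)$.
\end{theorem}
\begin{proof}
\textbf{Step 1.} For $b-a\ge n_0$, let $f:U_{a,b}\to\PP(V_{a,b}^*)$ be the morphism $x\mapsto V_{a,b}(x)$. Let $\Gamma\subseteq X\times\PP(V^*_{a,b})$ be the closure of its graph. If $(x',y)\in\Gamma$, then the hyperplane $y$ contains $V_{a,b}(x')$. If also $y=f(x)$ with $x\in U_{a,b}$, then Lemma~\ref{dichotomy} gives $x'\sim x$, and so $x'\in U_{a,b}$. Since $\Gamma$ is proper, it follows that $Y_{a,b}=f(U_{a,b})$ is open in its closure and that $f:U_{a,b}\to Y_{a,b}$ is proper. This map is birational, and its fibres are the equivalence classes.

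Let $\pi:X\to\XX=X/{\sim}$ be the topological quotient, formed on closed points. We have identified the open set $\pi(U_{a,b})$ with the variety $Y_{a,b}$. Call its structure sheaf $\mc A_{a,b}$. On this open set, $\pi_*\OO_X$ is a coherent $\mc A_{a,b}$-module. The stalk of $\mc A_{a,b}$ at $\pi(x)$ is the localization of $k[V_{a,b}/s]$ at the ideal of $x$, for any $s\in V_{a,b}\smallsetminus V_{a,b}(x)$. Consequently $\mc A_{a,b}\subseteq\mc A_{a',b'}$ on $Y_{a',b'}$ whenever $[a,b]\subseteq[a',b']$.

\textbf{Step 2.} We show that these sheaves agree on overlaps for long intervals. For $n\ge n_0$, let $\iota_n:Y_{0,n}\to Y_{0,n_0}$ be the natural morphism, and put
\[
\GG_n=\pi_*\OO_X\cap(\iota_n)_*\mc A_{0,n},
\]
the intersection being taken inside the constant sheaf $K$ on $Y_{0,n_0}$. This is an ascending chain of coherent subsheaves of $\pi_*\OO_X$, so it is constant for $n\ge n_1$, say. Moreover, $\GG_n$ restricts to $\mc A_{0,n}$ on $Y_{0,n}$.

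Let $n\ge n_1$ and $a\ge0$, and put $m=\max(n,b)$. On $Y_{0,n}\cap Y_{a,b}$ we have $\mc A_{a,b}\subseteq\GG_m=\GG_n=\mc A_{0,n}$. After translating, we see that for intervals of length at least $n_1$,
\[
\mc A_{a,b}\subseteq\mc A_{a',b'}\ \text{ on } Y_{a,b}\cap Y_{a',b'}\qquad\text{whenever } a'\le a.
\]
By symmetry, after enlarging $n_1$, the same inclusion holds whenever $b\le b'$. The two statements together give equality for any two intervals of length $n_1$. The first also gives $\mc A_{a,b}=\mc A_{a,a+n_1}$ on $Y_{a,b}$.

\textbf{Step 3.} By tameness, finitely many of the varieties $Y_{a,a+n_1}$ cover $\XX$. By Step~2 they glue to an integral scheme of finite type, on which $\sigma$ acts. The morphism $\pi$ is proper, surjective and birational. The diagonal of $\XX$ is the image of that of $X$ under the proper map $\pi\times\pi$, so $\XX$ is separated, and hence proper. Finally, the description of the stalks in Step~1 shows that the set $U_{a,b}$ of $\XX$ is $Y_{a,b}$ when $b-a\ge n_1$. The remaining assertions follow.
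\end{proof}

\begin{proposition}\label{data}
After $A$ is replaced by a Veronese ring, $\RR_n=\II_n\LL_n$ on $\XX$ for admissible data $(\XX,\II_\bullet,\LL,\sigma)$. If $A$ is generated in degree one, no replacement is needed, and $\II_\bullet$ is the basic system of a subscheme of codimension at least two.
\end{proposition}
\begin{proof}
\textbf{Step 1.} A theorem of MacRae \cite{Ma} states that a nonzero ideal of finite projective dimension in a noetherian local domain is a principal ideal times an ideal of grade at least two (possibly the unit ideal). By Lemma~\ref{perfect}, there is thus $m$ such that $\RR_n=\II'_n\DD_n$ for $n\ge m$, where $\DD_n=\RR_n^{**}$ is invertible and $\II'_n$ has grade at least two. Products of ideals of grade at least two have the same property, and the dual of such an ideal is $\OO_\XX$.

Suppose that $A$ is generated in degree one. Put $\LL=\DD_{0,m+1}\DD_{1,m+1}^{-1}$ and $\II=\RR_1\LL^{-1}$. Then $\II\,\II'_{1,m+1}=\II'_{0,m+1}$, and so $\II'_{0,m+1}\subseteq\II\subseteq\OO_\XX$. Hence $\II$ has grade at least two, and $\RR_n=\II\II^\sigma\cdots\II^{\sigma^{n-1}}\LL_n$.

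In general, $\DD_{a,0}\DD_{0,b}\DD_{a,b}^{-1}$ is an invertible ideal for $a\le-m$ and $b\ge m$. Given $x$, choose cuts $p\in(-m-\ell,-m]$ and $p'\in[m,m+\ell)$. If $-a,b\ge2m+\ell$, then factoring at these cuts and taking double duals shows that this ideal equals $\DD_{p,0}\DD_{0,p'}\DD_{p,p'}^{-1}$ at $x$. It is therefore independent of such $a$ and $b$; call it $\OO_\XX(-\Omega)$. After passing to a Veronese ring, this holds for all $a<0<b$. Put $\LL=\DD_1(\Omega)$. Induction gives $\LL_n=\DD_n(\Omega)$, and so $\RR_n=\II_n\LL_n$ with $\II_n=\OO_\XX(-\Omega)\II'_n$.

In both cases $Z$ is disjoint from $U_{-1,1}$, so tameness gives (S1). As $\RR$ is noetherian, Proposition~\ref{noeth} gives (S2). Each $\RR_n$ is globally generated by construction. It remains to prove that $\XX$ is projective and that $\LL$ is $\sigma$-ample.

\textbf{Step 2.} Put $\tau=\sigma^{n_1}$. For a closed set $T\subseteq Z_{0,n_1}$, let
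\[
\rho(T)=\limsup_{n\to\infty}\ \frac1n\max_{x\in\XX}\#\{0\le j<n:\tau^j(x)\in T\}.
\]
We claim that $\rho(T)=0$; this is a uniform variant of the density results of \cite{BGT,Gi,Pe}. By noetherian induction and subadditivity, we may assume that $T$ is irreducible and that the claim holds for its proper closed subsets. By (S1), $T$ is not periodic, so $T\cap\tau^{-i}T\ne T$ for $i\ge1$. Visits to $T$ that are not followed by another within $e$ steps have density at most $1/e$. Hence $\rho(T)\le1/e+\sum_{i=1}^e\rho(T\cap\tau^{-i}T)=1/e$ for every $e$, proving the claim.

\textbf{Step 3.} A noetherian cg algebra has subexponential growth \cite[Theorem~0.1]{SZ}. If $\sigma$ were not quasi-unipotent on the projective model $X$, then $A$ would have exponential growth \cite[Lemma~2.3 and Proposition~3.5]{RZ}. So Lemma~\ref{numerical}(1) applies to $(X,\tau)$.

Let $C\subseteq\XX$ be an integral curve, let $x\in C$, and put
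\[
p(j)=(\LL_{n_1}^{\tau^j}\cdot C)-\mult_xC.
\]
As $C$ is the image of a curve in $X$, we have $p\in\Pi$. Suppose that $\tau^j(x)\notin Z_{0,n_1}$. By Theorem~\ref{contract}, the global sections of $\LL_{n_1}^{\tau^j}$ immerse a neighbourhood of $x$. One of them then vanishes at $x$ but not on $C$, and so $p(j)\ge0$. By Step~2 there is $n$, independent of $C$ and $x$, for which Lemma~\ref{numerical}(1) holds and at most $n/2c$ of $p(0),\dots,p(n-1)$ are negative. Hence
\[
(\LL_{nn_1}\cdot C)-n\mult_xC=\sum_{j<n}p(j)\ \ge\ \sum_{j<n}|p(j)|-\frac nc\max_{j<n}|p(j)|\ \ge\ 0.
\]

Seshadri's criterion \cite[Theorem~I.7.1]{Ha} says that an invertible sheaf $\NN$ on a proper scheme is ample if, for some $\epsilon>0$, one has $(\NN\cdot C)\ge\epsilon\mult_xC$ for all $C$ and $x$. So $\LL_{nn_1}$ is ample and $\XX$ is projective. Pullback to $X$ is injective on numerical classes, so $\sigma$ is quasi-unipotent on $\XX$. Keeler's criterion completes the proof.
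\end{proof}

\section{Surjectivity in large degree}\label{sec-surj}
We now have $A\subseteq R(\XX,\II_\bullet,\LL,\sigma)$, and $V_{0,n}$ generates $\RR_n$. The aim of this section is to show that the two rings have a common Veronese ring. We first record two consequences of Theorem~\ref{contract}. Both visibly pass to Veronese rings.

\begin{lemma}\label{jets}
\begin{enumerate}
\item If $W\subseteq\XX$ is a periodic subvariety and $n\gg0$, then the ratios of the restrictions to $W$ of elements of $V_{0,n}$ generate $k(W)$.
\item Let $T\subseteq\XX$ be a finite subscheme with ideal $\JJ_T$. For $n\gg0$, the map $V_{0,n}\to\RR_n\otimes\OO_T$ is surjective and its kernel generates $\JJ_T\RR_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (S1), $W\not\subseteq Z_{0,n}$, and $V_{0,n}$ immerses $\XX\smallsetminus Z_{0,n}$ for $n\ge n_1$.

(2) For $j\gg0$, choose $s_j\in V_{j,j+1}$ generating $\LL^{\sigma^j}$ along $T$. By Lemma~\ref{cuts}, multiplication by $s_j$ identifies $\RR_j\otimes\OO_T$ with $\RR_{j+1}\otimes\OO_T$. Under these identifications the images of the $V_{0,j}$ increase, so they stabilize at a subspace $F$. For $j\gg0$, $F$ is stable under multiplication by $V_{j,j+n_1}/(s_j\cdots s_{j+n_1-1})$. These functions generate the algebra $\OO_T$, by Theorem~\ref{contract}. So $F$ is an $\OO_T$-submodule containing a generating set, which proves surjectivity.

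The kernels generate a right submodule of $\JJ_T\RR$; let $\MM$ be the quotient. Given a point $y$, surjectivity for the subscheme defined by $\JJ_T\mf m_y$ and Nakayama's lemma show that $\MM_n$ vanishes at $y$ for $n\gg0$. The decreasing closed sets $\bigcup_{n\ge m}\Supp\MM_n$ thus have empty intersection, and so $\MM_n=0$ for $n\gg0$.
\end{proof}

\begin{theorem}\label{surj}
There is $e\ge1$ such that $\overline A_n=\HB^0(\XX,\RR_n)$ for all multiples $n$ of $e$. If $A$ is generated in degree one, this equality holds for all $n\gg0$.
\end{theorem}
\begin{proof}
Call a periodic closed subscheme $Y$ \emph{good} if $\overline A_n\to\HB^0(\RR_n^Y)$ is surjective for all sufficiently divisible $n\ge1$. If $\XX$ is not good, choose $Y$ minimal among those that are not. We may pass to Veronese rings freely, so assume that $Y$ is invariant. Let $B$ be the image of $A$ in $R(Y)$. By Corollary~\ref{ring-ideals}(2) and minimality,
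\begin{equation}\label{no-ideal}
B\text{ contains no nonzero graded ideal of } R(Y).
\end{equation}

Suppose first that $Y$ is integral. By Lemma~\ref{jets}(1), the noetherian domains $B\subseteq R(Y)$ have the same graded quotient ring. By Corollary~\ref{ring-ideals}(3), there are then nonzero homogeneous elements $u,v\in B$ with $uR(Y)\subseteq B$ and $R(Y)v\subseteq B$. The ideal $R(Y)vuR(Y)$ contradicts \eqref{no-ideal}.

So $Y$ is not integral. Let $W$ be an associated subvariety of $Y$, with ideal $\mf p\ne0$. Let $\JJ\ne0$ be the annihilator of $\mf p$ in $\OO_Y$, and put $Y'=\mc V(\JJ)$. We may assume that $W$ and $Y'$ are invariant and, by minimality, that $B$ maps onto both $R(W)$ and $R(Y')$. Let $\mf a$ be the kernel of $B\to R(Y')$. Since $\JJ\mf p=0$, the kernel of $R(Y)\to R(W)$ annihilates $\mf a$ on both sides. As $B$ maps onto $R(W)$, it follows that $\mf a$ is an ideal of $R(Y)$. By \eqref{no-ideal}, $B\cong R(Y')$.

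Choose a finite subscheme $T\subseteq Y$ that is not contained in $Y'$. After translating $T$ by a power of $\sigma$, we may assume that it misses every $Z_{0,n}$. The maps $V_{0,n}\to\RR_n\otimes\OO_T$ then factor through $B\cong R(Y')$. Their kernels form a right ideal $\mf n$ of $R(Y')$. For $n\gg0$, Lemma~\ref{jets}(2) shows that $\mf n_n$ has codimension equal to the length of $T$, and that it generates $\JJ_T\RR_n^{Y'}$. By Corollary~\ref{ring-ideals}(1), $\mf n_n=\HB^0(\JJ_T\RR_n^{Y'})t^n$ for $n\gg0$. Its codimension is therefore at most the length of $T\cap Y'$, which is smaller than that of $T$. This contradiction shows that $\XX$ is good.

Finally, let $A$ be generated in degree one. Corollary~\ref{ring-ideals}(3) gives $R(\XX)_{n+1}=R(\XX)_nA_1$ for $n\gg0$. Equality in one large degree thus implies equality in all higher degrees.
\end{proof}

\section{The main theorem}
It remains to assemble the pieces.

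\begin{proof}[Proof of Theorem~\ref{main}]
Let $A$ be noetherian and birationally geometric. After passing to a Veronese ring we have $A_1\ne0$. Lemma~\ref{additive}, Proposition~\ref{tame-model}, Theorem~\ref{contract} and Proposition~\ref{data} embed a further Veronese ring in the ring of some admissible data. Theorem~\ref{surj} then gives the forward implication of (1). If $A$ is generated in degree one, the construction of the data involves no Veronese ring, and the last assertions of Proposition~\ref{data} and Theorem~\ref{surj} give the forward implication of (2).

Conversely, suppose that $A^{(e)}\cong R=R(X,\II_\bullet,\LL,\sigma)$ for admissible data. This covers the converse in (2) as well. By Corollary~\ref{ring-ideals}, $R$ is noetherian. Each nonzero $\bigoplus_jA_{i+je}$ embeds in $A^{(e)}$, as a right or as a left module, by multiplication by a suitable homogeneous element. So $A$ is noetherian.

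For $f\in k(X)$, let $\mf d=\{g\in\OO_X:gf\in\OO_X\}$. By Theorem~\ref{ample}, $\mf d\RR_n$ has a nonzero section $s$ for $n\gg0$, and $f=(fs)/s$. Hence $Q(A)=k(X)[t,t^{-1};\theta]$, where $\theta^e=\sigma$. On the closure of the image of $(1,\theta,\dots,\theta^{e-1}):X\dashrightarrow X^e$, the map $\theta$ is the automorphism $(x_0,\dots,x_{e-1})\mapsto(x_1,\dots,x_{e-1},\sigma x_0)$. So $A$ is birationally geometric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
(1) Let a valuation $\nu$ have centre $x\in X$, and take $a\gg0$. If $v,s\in V_{a,b}$, where $b\gg a$ and $\nu(s)$ is minimal, then $v/s\in\OO_{X,x}$. Every $f\in\OO_{X,x}$ has this form, because $\mf d\RR_{a,b}$ is globally generated for $b\gg a$, with $\mf d$ as above. Thus $A$ determines the local rings of $X$ inside $Q(A)_0$, and hence $(X,\sigma)$. For $n\gg0$, the set $Z_{0,n}$ is the locus where $\overline A_n\OO_X$ is not invertible, and it has the same dimension as $Z$.

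(2) Van den Bergh's theorem \cite[Theorem~5.2]{VdB} applies to a right noetherian bimodule algebra satisfying the conclusion of Theorem~\ref{ample}. It identifies $\qgr R(X)\simeq\qgr A$ with the category of coherent $\RR$-modules modulo those vanishing in large degree. For each point $x$, the module $P_x=\RR_{a,\bullet}\otimes k(x)$, with $a\gg0$, is simple in this category. Distinct points give objects with distinct supports. If $\MM$ is a nonzero object, some point $x$ lies in $\Supp\MM_n$ for infinitely many $n$. By Lemma~\ref{cuts}, its quotient $\MM\otimes k(x)$ is in large degree a nonzero sum of copies of $P_x$. So there are no other simple objects.

(3) If $Z=\emptyset$, then $A$ has finite codimension in a twisted homogeneous coordinate ring, and the result follows from \cite[Proposition~4.13]{ASZ}. Conversely, let $A$ be strongly noetherian. We argue by generic flatness, as in \cite{KRS}. Over an affine open set $\Spec C$, $\RR$ is a cyclic $C\otimes A$-module, so it is generically flat over $C$ by \cite[Theorem~0.1]{ASZ}. Hence $\bigcup_nZ_{0,n}$ is not dense. Its closure is invariant; let $\JJ\ne0$ be its ideal. Suppose that $x\in Z$. By (S1), the proper ideal $\II_{n,x}$ is independent of $n\gg0$, and it contains some power $\JJ^c_x$. Lemma~\ref{ideals} gives $\JJ_x^c=\JJ_x^c\II_{n,x}$, which contradicts Nakayama's lemma.
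\end{proof}

\section{Examples}
The first two examples show that the centres allowed by Theorem~\ref{main}(2) occur in every codimension. The third compares Theorem~\ref{main}(1) with the known results for surfaces.

Note that a \naive\ blowup algebra $R$ with admissible data has $R_{n+1}=R_nR_1$ for $n\gg0$, by Corollary~\ref{ring-ideals}(3). Its high Veronese rings, which are again \naive\ blowup algebras, are therefore generated in degree one.

\begin{example}\label{curve}
Let $\operatorname{char}k=0$ and let $\sigma=\operatorname{diag}(1,p_1,p_2,p_3)$ act on $\PP^3$, with the $p_i$ multiplicatively independent. Let $Z$ be an integral curve meeting no coordinate line, and choose $m\ge1$ with $\II_Z(m)$ globally generated. Then $R(\PP^3,Z,\OO(m),\sigma^e)$ is noetherian for all $e\gg0$.
\end{example}
\begin{proof}
The reduced invariant subschemes are unions of coordinate subspaces. Near a point of $Z$, such a union is empty or a plane not containing $Z$. So all of them are Tor-independent of $Z$. For an element of an algebraic group in characteristic zero, \cite[Theorem~1.9]{Si3} then says that any closed subscheme is Tor-independent of $\sigma^j(Z)$ for all but finitely many $j$. By the depth formula, two curves in $\PP^3$ that meet are not Tor-independent. For $e\gg0$ the translates of $Z$ under $\sigma^e$ are thus pairwise disjoint, and (S1) and (S2) follow.
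\end{proof}

\begin{example}
Let $2\le c\le d$, and let $z\in\PP^c$ have a critically dense orbit under an automorphism $\tau$, as in \cite{KRS}. Put $X=\PP^c\times\PP^{d-c}$, $\sigma=\tau\times1$ and $Z=\{z\}\times\PP^{d-c}$. The translates of $Z$ are disjoint. For a subvariety $W\subseteq X$, the sheaf $\OO_W$ is flat over a nonempty open subset of $\PP^c$, and this subset contains all but finitely many $\tau^j(z)$. So $Z$ is saturating of codimension $c$, and $R(X,Z,\OO(1,1),\sigma)$ is noetherian.
\end{example}

\begin{example}\label{adc}
Let $(X,\II_\bullet,\LL,\sigma)$ be admissible with $\dim X=2$. After passing to a Veronese subalgebra, there are ideals $\mc A,\DD,\mc C$ of finite colength with
\[
\II_n=\OO_X(-\Omega)\,\mc A\,\DD^\sigma\cdots\DD^{\sigma^{n-1}}\mc C^{\sigma^n}\qquad(n\ge1).
\]
This is the form of the sheaves in \cite{Si1}, here obtained over any algebraically closed field.
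\end{example}
\begin{proof}
By (S1), finitely many of the sets $X\smallsetminus Z_{p-r,p+r}$ cover $X$. Factoring at such $p$ shows that each $\II'_n$ is locally a product of ideals $\II'_{i,j}$ with $j-i$ bounded. So the finite sets $\mc V(\II'_n)$ lie in finitely many orbits. For a representative $x$ of each orbit, the stalk of $\II'_{a,b}$ at $x$ depends only on $[a,b]\cap[-m,m]$, for a fixed $m$. Let $e>2m$. Each $\sigma^e$-orbit in these orbits has a representative $y=\sigma^i(x)$ with $|i|\le e/2$. At $y$, the ideal $\II'_{ae,be}$ takes one value $\DD_y$ for $a<0<b$, one value $\mc A_y$ for $a=0<b$ and one value $\mc C_y$ for $a<0=b$. For all other $a<b$ it is the unit ideal. These stalks define the three ideals.
\end{proof}

\end{document}
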